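\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sbl}{\sigma^{\mathrm{BL}}}
\newcommand{\st}{\tilde\sigma}
\newcommand{\one}{\mathbf 1}
\newcommand{\nn}[1]{\bigl\|#1\bigr\|}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{Magnetic relaxation in a disc\\ and formation of a current sheet at the wall}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a viscous, perfectly conducting, incompressible fluid in a disc, with no-slip condition for the velocity and a magnetic field tangent to the wall. We prove that every sufficiently small smooth perturbation of a circular field with positive angular frequency generates a global solution. The field relaxes to the circular rearrangement of its initial value, which minimizes the energy in its frozen-in class. This confirms Moffatt's relaxation scenario for an open set of fields with closed lines and a magnetic null. Unless the initial field strength is constant along the wall, the relaxation creates a current sheet: the current concentrates in a layer of width $t^{-1/2}$, its maximum grows exactly like $t^{1/2}$, and the field converges in $L^2$ exactly like $t^{-1/4}$. The density of the limiting sheet is explicit.
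\end{abstract}

\textbf{MSC classes}\quad 35B35, 35B40, 35Q35, 76D10, 76W05

\tableofcontents

\section{Introduction}

\begin{subequations}\label{eq:MHD}
The viscous non-resistive magnetohydrodynamic system
\begin{equation}
\left\{\begin{aligned}
\p_tu+u\cdot\nabla u-\Delta u+\nabla p&=B\cdot\nabla B\\
\p_tB+u\cdot\nabla B&=B\cdot\nabla u\\
\dv u=\dv B&=0\\
(u,B)|_{t=0}&=(u_0,B_0)
\end{aligned}\right.
\end{equation}
governs the velocity $u$ and the magnetic field $B$ of a perfectly conducting fluid. We work in the unit disc $D\subset\mathbf R^2$, with
\begin{equation}\label{eq:BC}
u=0,\qquad B\cdot x=0\qquad\text{on }\p D.
\end{equation}
\end{subequations}
Write $u=\nabla^\perp\psi$ and $B=\nabla^\perp\varphi$, where $\nabla^\perp=(-\p_2,\p_1)$ and $\psi,\varphi$ vanish on $\p D$. The induction equation becomes $\p_t\varphi+u\cdot\nabla\varphi=0$. The field lines, which are the level curves of $\varphi$, are thus carried by the fluid and enclose constant areas. The current is $j=\Delta\varphi$.

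\paragraph{Well-posedness.}
Smooth divergence-free data satisfying \eqref{eq:BC} generate a unique local solution in a class that we call \emph{regular}; see Appendix~\ref{app:wp}. Such solutions are smooth inside $D$ for $t>0$, and $\nabla u$ and $B$ are continuous up to the wall. No further compatibility condition is needed, so the fluid may be released from rest.

\paragraph{Steady states and the relaxation problem.}
Solutions obey the energy law
\[
\frac12\frac{\mathrm d}{\mathrm dt}\int_D\bigl(|u|^2+|B|^2\bigr)=-\int_D|\nabla u|^2 .
\]
Moffatt \cite{Mof} argued that the fluid should therefore come to rest, and that $B$ should approach a magnetostatic equilibrium topologically accessible from $B_0$, possibly containing current sheets. The energy law alone gives neither the compactness needed for this conclusion nor the global regularity of the flow.

The simplest case is that of a field with a single null in a disc, whose variational side goes back to Arnold \cite{Arn}, \cite[Chapter III]{AK}. Every circular field $\omega x^\perp$ with $\omega$ radial is steady. Given $\varphi_0\le0$, let $\varphi_\infty$ be its increasing radial rearrangement,
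\[
|\{\varphi_\infty<s\}|=|\{\varphi_0<s\}|\quad\text{for all }s,\qquad B_\infty:=\nabla^\perp\varphi_\infty,\qquad j_\infty:=\Delta\varphi_\infty .
\]
By the P\'olya--Szeg\H o inequality, $B_\infty$ has the least energy among all fields with the same enclosed areas. The question is whether the dynamics reaches $B_\infty$, and whether current sheets appear on the way. We answer both parts near circular fields.

\paragraph{Main relaxation result.}
Set $\zeta=(1-|x|^2)(1+t)^{1/2}$.

\begin{theorem}\label{thm:relax}
Let $\omega_*\in C^\infty(\overline D)$ be radial and positive. There exist an integer $N$ and $\eps_*>0$ with the following property. Let $u_0,B_0\in C^\infty(\overline D)$ be divergence free, satisfy \eqref{eq:BC}, and be such that
\[
\eps_0:=\|u_0\|_{C^N}+\|B_0-\omega_*x^\perp\|_{C^N}\le\eps_* .
\]
Then $B_\infty$ is smooth, the regular solution of \eqref{eq:MHD} is global, and for all $t\ge0$ and $x\in D$,
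\begin{equation}\label{eq:main}
|u(t,x)|\lesssim\frac{\eps_0}{1+t},\qquad |B(t,x)-B_\infty(x)|\lesssim\frac{\eps_0}{1+\zeta}.
\end{equation}
In particular $\|B(t)-B_\infty\|_{L^2}\lesssim\eps_0(1+t)^{-1/4}$. The constants depend only on $\omega_*$.
\end{theorem}

\paragraph{The current sheet.}
The no-slip condition freezes $B$ on the wall, whereas $|B_\infty|$ is constant there. The mismatch turns out to be
\[
\mu:=|B_0|-\Bigl(\frac1{2\pi}\int_{\p D}\frac{\mathrm d\theta}{|B_0|}\Bigr)^{-1}\qquad\text{on }\p D .
\]

\begin{theorem}\label{thm:sheet}
The solution of Theorem~\ref{thm:relax} satisfies
\begin{equation}\label{eq:current}
|j(t,x)-j_\infty(x)|\lesssim\eps_0\frac{(1+t)^{1/2}}{(1+\zeta)^2},
\end{equation}
and for every $g\in C(\overline D)$,
\begin{equation}\label{eq:sheet}
\lim_{t\to\infty}\int_Dg\,j(t)\ud x=\int_Dg\,j_\infty\ud x+\int_{\p D}g\,\mu\ud\theta .
\end{equation}
If $|B_0|$ is not constant on $\p D$, then for $t\ge0$ and $1\le q\le\infty$,
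\begin{equation}\label{eq:sharp}
\|B(t)-B_\infty\|_{L^2}\simeq(1+t)^{-1/4},\qquad \|j(t)-j_\infty\|_{L^q}\simeq(1+t)^{\frac12(1-\frac1q)},
\end{equation}
with constants depending on the data.
\end{theorem}

\paragraph{Remarks on the two theorems.}
\begin{itemize}
\item No symmetry is imposed on the perturbation, and its tangential magnetic trace is arbitrary. The profile $\omega_*$ may have any size and any shear.
\item The condition for \eqref{eq:sharp} is open and dense among the admissible data. For $\omega_*=1$, an example is $u_0=0$, $\varphi_0=\frac12(|x|^2-1)(1+\epsilon x_1)$ with $\epsilon\ne0$ small. Generic perturbations thus stay small in $L^\infty$ and become unbounded in $H^1$.
\item The result is perturbative, and $N$ is large. We do not treat large data or other domains, and we do not identify the inner profile of the layer.
\end{itemize}

\paragraph{Related results and comparison with the Stokes-transport system.}
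Global small solutions of the planar system near a uniform field were obtained in $\mathbf R^2$ in \cite{LXZ,RWXZ} and in a flat strip in \cite{RXZ}. Cai, Han and Zhao \cite{CHZ} recently treated sheared fields on $\mathbf T\times\mathbf R$. Tan and Wang \cite{TW} handled a layer crossed by a uniform field, and singled out domains with a curved boundary as the final and difficult goal of this line of work. In all these results the background field has straight lines and no null. A field tangent to the boundary of a disc must have a null.

For Moffatt's inertialess relaxation equations, Beekie, Friedlander and Vicol \cite{BFV} proved the stability of a uniform field on $\mathbf T^2$ and gave three-dimensional examples with unbounded current. Tan \cite{Tan} identified the planar limit as a rearrangement. Mohammadkhani and Nguyen \cite{MN} treated shear fields in a channel and a class of $2.5$-dimensional fields. In three dimensions, Ciampa and Luc\`a \cite{CL} approach relaxation for the MHD system by a stable manifold method, while Enciso and Peralta-Salas \cite{EP} found obstructions to it. Inflation of the current driven by a Couette flow is proved in \cite{DKZ}. We know of no earlier proof, for \eqref{eq:MHD}, of relaxation for an open set of fields with a null, or of convergence to a current sheet.

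Our starting point is the work of Dalibard, Guillod and Leblond \cite{DGL} on the Stokes-transport system. They discovered that traces frozen by the no-slip condition produce self-similar boundary layers as $t\to\infty$, and that these layers set the rate of relaxation. We take three ideas from them. Subtracting a shrinking lift of the traces restores the integrations by parts in high-order estimates. The faster decay of the velocity can be read from the time derivative of the transported scalar. The limit is a rearrangement (see also Park \cite{Park}, who uses it as the reference state). In their nonlinear theorems the perturbation vanishes at the wall together with its normal derivative, which makes the layer linear at leading order. We make no such assumption on the normal derivative, and in our layer the nonlinear terms scale exactly like the linear ones.

We also use conormal derivatives and their tame estimates, as in \cite{Gues,MR}, and a good unknown in the spirit of \cite{Ali,LXY}. The hidden damping of derivatives along the field is the mechanism of \cite{LXZ,RWXZ}.

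\subsection*{Schemes of proofs}

\paragraph{Rewriting of the equations.}
Let $(r,\theta)$ be polar coordinates, $R=x^\perp\cdot\nabla=\p_\theta$, and $\{G,H\}=\nabla^\perp G\cdot\nabla H$. Write
\[
B_\infty=\omega x^\perp,\qquad \eta=\varphi-\varphi_\infty=\omega\sigma .
\]
The vorticity equation is $\p_t\Delta\psi+\{\psi,\Delta\psi\}-\Delta^2\psi=\{\varphi,\Delta\varphi\}$. Since $j_\infty=2\omega+r\p_r\omega$, the linear part of its right-hand side is $\omega\Delta R\eta-r^{-1}(\p_rj_\infty)R\eta=-MR\sigma$, where
\[
Mv:=-\dv(\omega^2\nabla v)+r^{-1}\p_r(\omega^2)\,v .
\]
Hence \eqref{eq:MHD} is equivalent to
\begin{equation}\label{eq:sys}
\left\{\begin{aligned}
\p_t\sigma&=R\psi-f,& f&:=\omega^{-1}\{\psi,\eta\},\\
\p_t\Delta\psi-\Delta^2\psi+MR\sigma&=\dv F,\qquad& F&:=\{\eta,\nabla\eta\}-\{\psi,\nabla\psi\},
\end{aligned}\right.
\end{equation}
with $\sigma=\psi=\p_r\psi=0$ on $\p D$.

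\paragraph{Size of the layer.}
This paragraph is heuristic. Near the wall, with $z=1-r$, the slow linear dynamics is $\p_z^4\p_t\sigma=-\omega^2\p_z^2\p_\theta^2\sigma$, which selects the scale $z\sim t^{-1/2}$. As $\p_z\sigma$ is frozen at the wall, we expect $\sigma\sim t^{-1/2}$ and $\psi\sim t^{-3/2}$ in the layer, and $\|\sigma\|_{H^2}\sim t^{1/4}$. The terms $f$ and $R\psi$ then have the same order in $t$. So we cannot afford any loss in the decay rates, even a logarithmic one.

\paragraph{Bootstrap.}
We propagate $L^2$ bounds at high order and pointwise bounds at low order, all with this exact scaling. For the former, we subtract a lift of the trace, divide by the normalized azimuthal field, and test the vorticity equation against the angular derivative of the result. For the latter, interpolation gives the right bounds up to a factor $(1+\zeta)^{1/8}$. We remove this factor by using in turn the force balance, the conservation of areas, the balance of angular momentum, and the transport equation.

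\paragraph{Notation.}
The angular mean of $G$ is $\bar G$, and $G'=G-\bar G$. We set
\[
d=1-r^2,\qquad \ell=(1+t)^{-1/2},\qquad \delta=\min(d,\ell),\qquad \Theta=(1+T)^{1/4},
\]
so that $\zeta=d/\ell$ and $d\simeq\delta(1+\zeta)$. The conormal vector fields are
\[
Z_0=t\p_t,\qquad Z_1=d\p_1,\qquad Z_2=d\p_2,\qquad Z_3=R,
\]
and $Z^\alpha$ is a word of length $|\alpha|$ in them. A word is \emph{spatial} if it does not contain $Z_0$, and \emph{tangential} if it contains only $Z_0$ and $Z_3$. The index $l$ in $Z_l$ always runs over $\{1,2,3\}$. We use the pointwise quantities
\[
|G|_{n,i}=\sum_{|\alpha|\le n}\sum_{k\le i}d^k|\nabla^kZ^\alpha G|,\qquad |G|_n=|G|_{n,0},
\]
and a superscript $\tau$ restricts the sum to tangential words. The norm of $L^2((0,T)\times D)$ is $\|\cdot\|$, the scalar product of $L^2(D)$ is $\ip{\cdot,\cdot}$, and
\[
\|G\|_{n;i}=\sum_{|\alpha|\le n}\|Z^\alpha G\|_{L^2(0,T;H^i)} .
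\]
Unless stated otherwise, implicit constants depend only on $\omega_*$. Commutation rules, Hardy's inequality and the product estimate are collected in Appendix~\ref{app:calc}.

\section{Relaxation to the circular rearrangement: proof of Theorem \ref{thm:relax}}

We first describe the limit and lift the frozen trace. We then gather the linear estimates, and run the bootstrap argument in the last three subsections. Throughout, $m=602$, and $N$ is large in terms of $m$.

\subsection{The limit field and the frozen trace}

\begin{lemma}\label{lem:limit}
For each $n$, if $N$ is large and $\eps_0$ is small, then $\varphi_\infty\in C^\infty(\overline D)$ and
$\|\omega-\omega_*\|_{C^n}+\|\sigma_0\|_{C^n}\lesssim\eps_0$, where $\sigma_0=(\varphi_0-\varphi_\infty)/\omega$.
\end{lemma}

\begin{proof}
A smooth radial function $g$ satisfies
\begin{equation}\label{eq:radial}
\frac{\p_rg}{r}=\int_0^1s\,\Delta g(sx)\ud s,\qquad \frac{g-g(0)}{r^2}=\int_0^1\!\!\int_0^1s_1s_2\,\Delta g(s_1s_2x)\ud s_1\mathrm ds_2 .
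\end{equation}
In particular it is a smooth function of $r^2$, and each derivative in $r^2$ costs two derivatives in $x$.

Write $\omega_*x^\perp=\nabla^\perp h(r^2)$ with $h(1)=0$, and extend $h$ to an increasing diffeomorphism of $\mathbf R$. The function $A=h^{-1}(\varphi_0)$ equals $r^2+O(\eps_0)$ in $C^{N+1}$ and equals $1$ on $\p D$. It is strictly convex, with minimum $A_0=O(\eps_0)$ at a point $x_0=O(\eps_0)$. By Taylor's formula, $A-A_0=(x-x_0)\cdot H(x)(x-x_0)$, with $H$ smooth, symmetric and equal to $I+O(\eps_0)$ in $C^{N-1}$. Set
\[
\Xi=(1-A_0)^{-1/2}H^{1/2}(x-x_0),\qquad\text{so that}\qquad A=A_0+(1-A_0)|\Xi|^2 .
\]
The map $\Xi$ is $O(\eps_0)$-close to the identity and preserves $\p D$, so it is a diffeomorphism of $\overline D$. Let $\pi b(s)$ be the area of $\{|\Xi|^2<s\}$. The derivative of $b$ is the mean of $\det\nabla\Xi^{-1}$ on the circle $r^2=s$. Hence $b$ is a smooth diffeomorphism of $[0,1]$, equal to the identity up to $O(\eps_0)$ in $C^k$ for $2k\le N-2$. The lemma follows from the formula $\varphi_\infty=h\bigl(A_0+(1-A_0)b^{-1}(r^2)\bigr)$.
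\end{proof}

The nonlinear terms will be handled with the identity
\[
\nabla^\perp G=(x\cdot\nabla G)\,x^\perp+d\nabla^\perp G-x\,RG .
\]
It has two consequences. First,
\begin{equation}\label{eq:bracket}
\{G,H\}=d^{-1}\sum_{l_1,l_2=1}^3a_{l_1l_2}\,Z_{l_1}G\;Z_{l_2}H,\qquad a_{l_1l_2}\in C^\infty(\overline D).
\end{equation}
Second,
\begin{equation}\label{eq:cV}
\omega^{-1}\nabla^\perp\eta=c\,x^\perp+V,\qquad c:=\omega^{-1}x\cdot\nabla\eta,\qquad V:=\omega^{-1}(d\nabla^\perp\eta-xR\eta),
\end{equation}
where $dc$ and $V$ are combinations of the $Z_l\eta$ with smooth coefficients.

On a bounded time interval, a regular solution satisfies $|\psi|_n=O(d^2)$ and $|\sigma|_n=O(d)$ for all $n$. By \eqref{eq:sys} and \eqref{eq:bracket}, $|\p_t\sigma|_n=O(d^2)$. Thus
\begin{equation}\label{eq:frozen}
\nabla\sigma(t)=\nabla\sigma_0\qquad\text{on }\p D .
\end{equation}
Let $\chi$ be smooth, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$, and set
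\[
\sbl=\sigma_0\,\chi(\zeta),\qquad \st=\sigma-\sbl .
\]
Then $Z^\alpha\st\in H^2_0(D)$ for all $\alpha$. Since $\sigma_0$ vanishes on $\p D$,
\begin{equation}\label{eq:lift}
d^{-1}|\sbl|_{m+3}+\ell\,|\nabla^2\sbl|_m\lesssim\eps_0\one_{d\le\ell},\qquad
|\p_t\sbl|_{m+2}\lesssim\eps_0\ell^3\one_{\ell/2\le d\le\ell}.
\end{equation}
Note also that $\|\one_{d\le\ell}\|\le\|\delta/d\|\lesssim\Theta$.

\subsection{Linear estimates}

Let $Q(v,w)=\int_D\omega^2\nabla v\cdot\nabla w+r^{-1}\p_r(\omega^2)vw$ be the bilinear form of $M$, and $Q(v)=Q(v,v)$. It is invariant under rotations.

\begin{lemma}[Coercivity]\label{lem:coer}
If $v\in H^1_0(D)$ and $\bar v=0$, then $Q(v)\ge(\min\omega^2)\|\nabla v\|_{L^2}^2$.
\end{lemma}

\begin{proof}
By density, assume that $v$ is smooth, so that $v(0)=0$. An integration by parts in $r$ gives
\[
Q(v)=\int_D\omega^2\Bigl[\Bigl(\p_rv-\frac vr\Bigr)^2+\frac{(Rv)^2-v^2}{r^2}\Bigr]\ud x .
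\]
The bracket has a nonnegative integral on every circle. The same identity with $\omega=1$ shows that its integral over $D$ is $\|\nabla v\|_{L^2}^2$.
\end{proof}

We use the classical $L^2$ maximal regularity of the Stokes system \cite{Tem}, written for the stream function. If $h\in L^2(0,T;H^{-1})$ and $\psi(0)\in H^2_0$, the equation $\p_t\Delta\psi-\Delta^2\psi=h$ has a unique solution with values in $H^2_0$, and uniformly in $T$,
\begin{equation}\label{eq:stokes}
\|\psi\|_{L^\infty H^2}+\|\psi\|_{L^2H^3}+\|\p_t\psi\|_{L^2H^1}\lesssim\|\psi(0)\|_{H^2}+\|h\|_{L^2H^{-1}} .
\end{equation}
Commuting $Z_l$ with a smooth differential operator of order $k\geq1$ gives an operator of order at most $k$, which maps $H^{k-1}$ to $H^{-1}$. Also $[\p_t,Z_0]=\p_t$. Therefore \eqref{eq:sys} implies, for $|\alpha|=n$,
\begin{equation}\label{eq:commuted}
\begin{gathered}
\p_t\Delta Z^\alpha\psi-\Delta^2Z^\alpha\psi+MZ^\alpha R\sigma=h_\alpha,\\
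\|h_\alpha\|_{L^2H^{-1}}\lesssim\|F\|_{n;0}+\|\p_t\psi\|_{n-1;1}+\|\psi\|_{n-1;3}+\|R\sigma\|_{n-1;1},
\end{gathered}
\end{equation}
where terms of order $-1$ are zero.

The last linear estimate describes the response of $M$ to a force concentrated in the layer. Put $\kappa=\min(\zeta^{-1/2},\zeta^{-3/2})$. Then $d\kappa\le\ell$ and $\int_0^1\kappa\ud r\lesssim\ell$.

\begin{lemma}\label{lem:ell}
Fix $t$, and consider only spatial words. Suppose that $Mv=\dv G$, with $Z^\alpha v\in H^1_0$ and $Z^\alpha G\in L^2$ for all $\alpha$. Suppose that $v$ and the radial component $G^r$ have zero angular mean. If $|G|_{n+3}\le\kappa$, then
\[
|v|_n\lesssim\ell,\qquad |\nabla v|_n\lesssim\kappa+\ell d^{-1/2}.
\]
\end{lemma}

\begin{proof}
Write $O(\ell)$ for any $H$ with $|H|_{n+2}\lesssim\ell$. Let $\chi_1(r)$ be smooth, equal to $0$ for $r\le1/4$ and to $1$ for $r\ge1/2$, and set $\mathcal Ig=\chi_1(r)\int_r^1g(s,\theta)\ud s$. The functions
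\[
\Phi=\mathcal I(\omega^{-2}G^r),\qquad \mathcal I(RG^\theta),\qquad (1-\chi_1)G
\]
are $O(\ell)$. Moreover,
\[
G+\omega^2\nabla\Phi=\chi_1G^\theta e_\theta+O(\ell),\qquad
\dv(\chi_1G^\theta e_\theta)=-\dv\bigl(r^{-1}\mathcal I(RG^\theta)e_r\bigr)+O(\ell).
\]
Hence $y=v-\Phi\in H^1_0$ has zero angular mean and solves $My=\dv O(\ell)+O(\ell)$. Lemma~\ref{lem:coer} gives $\|y\|_{H^1}\lesssim\ell$.

The same bound holds for $Z^\alpha y$ with $|\alpha|\le n+2$, by induction on $|\alpha|$. Indeed, the previous orders bound $Z^\alpha y$ in $L^2$ and $MZ^\alpha y$ in $H^{-1}$, and we test against $Z^\alpha y\in H^1_0$. By \eqref{eq:embed}, $|\nabla y|_n\lesssim\ell d^{-1/2}$, and integration from the wall gives $|y|_n\lesssim\ell$. Finally $|\nabla\Phi|_n\lesssim\kappa+\ell$.
\end{proof}

\subsection{Bootstrap argument}

\paragraph{Bootstrap assumption.}
For $0\le n\le m$ and $T>0$, define
\begin{align*}
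Y_n&=\sup_{t\le T}\sum_{|\alpha|\le n}\|Z^\alpha\sigma(t)\|_{H^2}+\|R\sigma\|_{n;1}+\|\psi\|_{n;3}+\|\p_t\psi\|_{n;1},\\
W&=\nn{\ell^{-1}|\nabla^2\psi|^\tau_m},
\end{align*}
and $Y_{-1}=0$. The bootstrap assumption on $[0,T_1]$ is
\begin{gather}
Y_m+W\le\eps\Theta\qquad\text{for all }T\le T_1,\label{eq:H1}\\
|\sigma|_5\le\eps\delta,\qquad|\psi|_5\le\eps\ell\delta d,\qquad|\psi'|_5\le\eps\ell\delta^2\qquad\text{on }(0,T_1]\times D.\label{eq:H2}
\end{gather}

\begin{proposition}\label{prop:boot}
There is a constant $K$ such that, for $\eps_0$ small, the solution is global and satisfies \eqref{eq:H1}--\eqref{eq:H2} for all $T_1$, with $\eps=K\eps_0$.
\end{proposition}

Theorem~\ref{thm:relax} follows, since \eqref{eq:H2} gives $|\nabla\psi|\lesssim\eps\ell^2$ and $|\nabla\eta|\lesssim\eps\delta/d$.

Let $T_0\ge2$. By Proposition~\ref{prop:local}, there is $K_0=K_0(T_0)\ge1$ such that, for $\eps_0$ small, the lifespan $T^*$ exceeds $T_0$ and \eqref{eq:H1}--\eqref{eq:H2} hold on $[0,T_0]$ with $K_0\eps_0$ in place of $\eps$. Take $K>K_0$, put $\eps=K\eps_0$, and assume that
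\[
\lambda:=\eps+T_0^{-1/2}+K_0/K
\]
is small. Suppose that \eqref{eq:H1}--\eqref{eq:H2} hold for some $T_1\in[T_0,T^*)$. We shall prove that they hold with $\eps'$ in place of $\eps$. Here $\eps'$ denotes a quantity of the form $C\lambda^\nu\eps$, where $C$ and $\nu\in(0,1]$ depend only on $\omega_*$ and may change from line to line. No implicit constant below depends on $T_0$, $K$ or $T_1$.

\paragraph{Preliminary bounds.}
Let $T\le T_1$. By \eqref{eq:H1} and \eqref{eq:lift}, $\|Z^\alpha\st(t)\|_{H^2}\lesssim\eps\ell^{-1/2}$ for $|\alpha|\le m$. Hardy's inequality \eqref{eq:hardy} and \eqref{eq:lift} then give
\begin{equation}\label{eq:A}
\nn{\ell d^{-2}|\st|_{m,2}}+\nn{d^{-1}|R\sigma|_{m,1}}+\nn{\delta d^{-2}\bigl(|\sigma|_{m,2}+|Z_l\eta|_{m,1}\bigr)}\lesssim\eps\Theta .
\end{equation}
If the word $\alpha$ is not tangential, then
\begin{equation}\label{eq:nontan}
|Z^\alpha\nabla^2\psi|\lesssim d\,|\nabla^3\psi|_{|\alpha|-1}.
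\end{equation}
Using $Y_m$ for these words and $W$ for the others, we find $\nn{\delta\ell^{-1}d^{-1}|\nabla^2\psi|_m}\lesssim\eps\Theta$. As $\delta/d$ is nondecreasing in $r$, \eqref{eq:hardy} yields
\begin{equation}\label{eq:B}
\nn{\delta\ell^{-1}d^{-3}|\psi|_{m,3}}+\nn{\ell^{-1}d^{-2}|\psi|^\tau_{m,2}}\lesssim\eps\Theta .
\end{equation}
Splitting the time interval at $T_0$ gives $\nn{|\nabla^2\psi|^\tau_m}\le K_0\eps_0\Theta+T_0^{-1/2}W\le\lambda\eps\Theta$. With \eqref{eq:nontan}, this implies
\begin{equation}\label{eq:small}
\|\psi\|_{n;2}\lesssim Y_{n-1}+\lambda\eps\Theta,\qquad 0\le n\le m .
\end{equation}

We also have
\begin{equation}\label{eq:Ff}
\|F\|_{m;0}+\|f\|_{m;1}\lesssim\eps^2\Theta,\qquad \|\p_t\sigma\|_{m;1}\lesssim\eps\Theta .
\end{equation}
Indeed, by \eqref{eq:bracket}, $\{\eta,\nabla\eta\}$ is a smooth combination of the products $d^{-2}(Z_{l_1}\eta)(dZ_{l_2}\nabla\eta)$. Both factors are $O(\eps\delta)$, so Lemma~\ref{lem:prod} and \eqref{eq:A} apply. In $\{\psi,\nabla\psi\}$, both $\nabla\psi$ and $\nabla^2\psi$ are $O(\eps)$, and no weight is needed. For $f$, the same lemma gives the bound
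\[
\eps\sum_l\Bigl(\nn{\delta d^{-2}|Z_l\psi|_{m,1}}+\nn{\ell\delta d^{-1}|Z_l\eta|_{m,1}}\Bigr)\lesssim\eps\|\psi\|_{m;2}+\eps^2\Theta .
\]
The estimate of $\p_t\sigma$ then follows from \eqref{eq:sys}.

\subsection{Improvement of the high-order bounds}

\begin{lemma}\label{lem:Y}
For all $T\le T_1$, $Y_m\le\eps'\Theta$.
\end{lemma}

\begin{proof}
Fix $0\le k\le n\le m$ and put $\mathcal E=Y_{n-1}+\lambda\eps\Theta$, so that $(\eps^2+\eps_0)\Theta\lesssim\mathcal E\lesssim\eps\Theta$. Let $\mathbf Z$ be the vector of all spatial words of length $n-k$. Set $P_i=Z_0^i\mathbf Z$ and $P=P_k$. Since $Z_1R=RZ_1+Z_2$ and $Z_2R=RZ_2-Z_1$,
\[
P_iR=\mathcal RP_i,\qquad \mathcal R=R+J,
\]
where $J$ is a constant skew-symmetric matrix. Thus $\mathcal R$ is skew-adjoint and commutes with $\Delta$. We also have $\p_tP=\sum_{i\le k}\binom kiP_i\p_t$.

\smallskip
\emph{Step 1: the good unknown.} Call $S$ \emph{negligible} if
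\[
\nn{\ell^{-1}d^{-2}|S|_{0,2}}\lesssim(\eps^2+\eps_0)\Theta .
\]
If $|\beta|,|\gamma|\le m$ and $|\beta|+|\gamma|\le m+2$, then $d^{-1}Z^\beta\psi\,Z^\gamma\sigma$ is negligible. Indeed, Lemma~\ref{lem:prod} and \eqref{eq:H2} bound its norm by
\[
\eps\nn{\delta\ell^{-1}d^{-3}|\psi|_{m,2}}+\eps\nn{\delta d^{-2}|\sigma|_{m,2}}\lesssim\eps^2\Theta .
\]
By \eqref{eq:bracket} and Leibniz' rule, $P_if$ is therefore negligible for $i<k$. Up to negligible terms,
\[
Pf=u\cdot\nabla P\sigma+\omega^{-1}\{P\psi,\eta\}=u\cdot\nabla P\sigma-cRP\psi-V\cdot\nabla P\psi .
\]
From \eqref{eq:H2} we have $|dc|_4+|V|_4\lesssim\eps\delta$. So \eqref{eq:B} shows that $V\cdot\nabla P\psi$, $cJP\psi$ and $cP_iR\psi$ with $i<k$ are negligible. By \eqref{eq:lift}, so is $D_tP\sbl$, where $D_t=\p_t+u\cdot\nabla$. We obtain
\[
D_tP\st=(1+c)\sum_{i\le k}\binom kiP_iR\psi+\text{negligible terms}.
\]
Our bounds do not control $cPR\psi$ in this norm, and we remove it by setting
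\[
\xi:=\frac{P\st}{1+c}\in H^2_0(D).
\]
By \eqref{eq:sys}, \eqref{eq:bracket} and \eqref{eq:H2}, $|\p_t\sigma|_3\lesssim\eps\ell^2d$ and $|u\cdot\nabla c|_2\lesssim\eps\ell^2$. Hence $|D_tc|_{0,2}\lesssim\eps\ell^2$, and $(D_tc)P\st$ is negligible by \eqref{eq:A}. Consequently
\begin{equation}\label{eq:xi}
D_t\xi=\sum_{i\le k}\binom ki\mathcal RP_i\psi+S,\qquad S\text{ negligible}.
\end{equation}
Furthermore,
\[
\mathcal R\xi-PR\sigma=-\frac{c}{1+c}PR\st-PR\sbl-\frac{Rc}{(1+c)^2}P\st ,
\]
so that \eqref{eq:lift} and \eqref{eq:A} give
\begin{equation}\label{eq:Rxi}
\|\mathcal R\xi-PR\sigma\|_{L^2H^1}\lesssim\mathcal E,\qquad
\nn{\ell d^{-2}|\xi|_{0,2}}+\nn{\delta d^{-2}|R\xi|_{0,1}}\lesssim\eps\Theta .
\end{equation}

\smallskip
\emph{Step 2: the energy identity.} Apply $\Delta$ to \eqref{eq:xi} and multiply by $\Delta\xi$. The term $\ip{u\cdot\nabla\Delta\xi,\Delta\xi}$ vanishes. The commutator is
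\[
[\Delta,u\cdot\nabla]\xi=\{\Delta\psi,\xi\}+2\{\p_1\psi,\p_1\xi\}+2\{\p_2\psi,\p_2\xi\},
\]
and \eqref{eq:bracket} and \eqref{eq:H2} bound it pointwise by $C\eps\ell\bigl(\delta d^{-2}|R\xi|_{0,1}+\ell d^{-2}|\xi|_{0,2}\bigr)$. Since $\|\ell\Delta\xi\|\lesssim\eps\Theta$, this commutator and $S$ contribute $O(\eps\Theta\mathcal E)$ after integration in time.

Because $\mathcal R\xi\in H^2_0$, there is no boundary term in
\[
\ip{\Delta\mathcal RP_i\psi,\Delta\xi}=-\ip{\Delta P_i\psi,\Delta\mathcal R\xi}=\ip{\nabla\Delta P_i\psi,\nabla\mathcal R\xi}.
\]
For $i<k$ we have $\|\nabla\Delta P_i\psi\|\lesssim Y_{n-1}$. Put $v=PR\sigma$. By \eqref{eq:Rxi} and $\|\xi(0)\|_{H^2}\lesssim\eps_0$, we get for $t\le T$
\[
\frac12\|\Delta\xi(t)\|_{L^2}^2=\int_0^t\ip{\nabla\Delta P\psi,\nabla v}+O(\eps\Theta\mathcal E).
\]
Now test \eqref{eq:commuted} against $v\in H^1_0$. Its right-hand side is $O(\mathcal E)$ in $L^2H^{-1}$ by \eqref{eq:Ff}. This yields
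\begin{equation}\label{eq:energy}
\frac12\|\Delta\xi(t)\|_{L^2}^2+\int_0^tQ(v)=\int_0^t\ip{\nabla\p_tP\psi,\nabla v}+O(\eps\Theta\mathcal E).
\end{equation}

\smallskip
\emph{Step 3: inertia and induction.} After an integration by parts in time, the integral on the right of \eqref{eq:energy} equals
\[
\Bigl[\ip{\nabla P\psi,\nabla\mathcal RP\sigma}\Bigr]_0^t+\int_0^t\ip{\nabla\mathcal RP\psi,\nabla\p_tP\sigma}.
\]
The last integral is $O(\eps\Theta\mathcal E)$ by \eqref{eq:small} and \eqref{eq:Ff}. In the bracket, $\|\nabla\mathcal RP\sigma\|_{L^2}\lesssim\eps\Theta$ and
\[
\|\nabla P\psi\|^2_{L^2}\lesssim\eps_0^2+\|\psi\|_{n;1}\|\p_t\psi\|_{n;1}\lesssim\eps\Theta\mathcal E .
\]
So the left-hand side of \eqref{eq:energy} is $O\bigl((\eps\Theta)^{3/2}\mathcal E^{1/2}\bigr)$.

If $k=n$, then $\bar v=0$ and Lemma~\ref{lem:coer} applies to $v$. If $k<n$, we use instead $Q(v)\ge(\min\omega^2)\|\nabla v\|_{L^2}^2-C\|v\|_{L^2}^2$ and $\|v\|\lesssim Y_{n-1}$. In both cases \eqref{eq:energy} controls $\|\nabla v\|$. It also controls $\|P\sigma(t)\|_{H^2}\lesssim\|\Delta\xi(t)\|_{L^2}+\eps_0\Theta$. The two remaining terms of $Y_n$ are bounded by applying \eqref{eq:stokes} to \eqref{eq:commuted}. Summing over $k$, we obtain
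\[
\frac{Y_n}{\eps\Theta}\lesssim\Bigl(\frac{Y_{n-1}}{\eps\Theta}+\lambda\Bigr)^{1/4}.
\]
The lemma follows by induction on $n$.
\end{proof}

\begin{lemma}\label{lem:W}
For all $T\le T_1$, $W^2\lesssim Y_m^2+\eps^3\Theta^2$. Hence $W\le\eps'\Theta$.
\end{lemma}

\begin{proof}
Here $P=Z_0^kR^n$ with $k+n\le m$, and we use the tangential version of Lemma~\ref{lem:prod}. Apply $P$ to the second equation of \eqref{eq:sys}, test against $-tP\psi$, and use $R\psi=\p_t\sigma+f$. This gives
\[
\ip{\nabla(tP\p_t\psi),\nabla P\psi}+t\|\Delta P\psi\|_{L^2}^2+Q(P\sigma',tP\p_t\sigma')=-tQ(P\sigma',Pf)-t\ip{P\dv F,P\psi}.
\]
The operator $tP\p_t-t\p_tP$ is a combination of tangential words of length at most $m$. Moreover $\|P\sigma'\|_{H^1}\le\|PR\sigma\|_{H^1}$, and $Q(P\sigma')\ge0$. Integrating in time, we find
\begin{equation}\label{eq:Wid}
\|t^{1/2}\Delta P\psi\|^2\lesssim Y_m^2+\Bigl|\int_0^TtQ(P\sigma',Pf)\Bigr|+\Bigl|\int_0^Tt\ip{P\dv F,P\psi}\Bigr| .
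\end{equation}
It suffices to show that both integrals are $O(\eps^3\Theta^2)$.

\smallskip
\emph{Step 1: the transport term.} We claim that
\begin{equation}\label{eq:f12}
Pf=Rf_1+f_2,\qquad\nn{\ell^{-2}d^{-1}|f_i|_{0,1}}\lesssim\eps^2\Theta,\qquad f_1=0\ \text{ if }k+n<m .
\end{equation}
This bounds the first integral, after moving $R$ onto $P\sigma'$. Let $a=r^{-1}\p_r\bar\psi$ be the mean angular velocity. By \eqref{eq:cV},
\begin{equation}\label{eq:fsplit}
f=aR\sigma-V\cdot\nabla\psi'-cR\psi' .
\end{equation}
By \eqref{eq:radial} and \eqref{eq:H2},
\[
|a|_{0,1}\lesssim\eps\ell\delta,\qquad |R\sigma|_{0,1}\lesssim\eps\delta,\qquad|R\sigma|\lesssim\eps r\delta .
\]
Since $a$ and $a+r\p_ra$ are the eigenvalues of $\nabla^2\bar\psi$, we also have $|a|^\tau_m+rd|\nabla a|^\tau_m\lesssim d^{-1}|\bar\psi|^\tau_{m,2}$. Apply Lemma~\ref{lem:prod} to the products $a\,R\sigma$, $a\,(d\nabla R\sigma)$ and $(d\nabla a)R\sigma$. The norm of $P(aR\sigma)$ in \eqref{eq:f12} is then bounded by a multiple of
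\[
\eps\nn{d^{-1}|R\sigma|_{m,1}}+\eps\nn{\ell^{-1}d^{-2}|\psi|^\tau_{m,2}}\lesssim\eps^2\Theta .
\]
For $V\cdot\nabla\psi'=d^{-1}V\cdot(d\nabla\psi')$, we use $|\psi'|_5\le\eps\ell\delta^2$ and obtain the bound
\[
\eps\nn{\delta\ell^{-2}d^{-2}|\psi|^\tau_{m,2}}+\eps\sum_l\nn{\delta^2\ell^{-1}d^{-2}|Z_l\eta|_{m,1}}\lesssim\eps^2\Theta .
\]
The same bound holds for $Z^\beta c\,Z^\gamma\psi'$ when $\beta,\gamma$ are tangential, $|\beta|,|\gamma|\le m$ and $|\beta|+|\gamma|\le m+1$. This covers every term of $P(cR\psi')$, except $cRP\psi'$ when $k+n=m$. We write that term as $R(cP\psi')-(Rc)P\psi'$, which proves \eqref{eq:f12}.

\smallskip
\emph{Step 2: tangential derivatives of $\sigma$.} We have
\begin{equation}\label{eq:tansig}
\nn{d^{-1}|\sigma|^\tau_{m,1}}\lesssim\eps\Theta .
\end{equation}
For $\sigma'$ this follows from \eqref{eq:A} and the Poincar\'e inequality on circles. For $\bar\sigma$ itself it follows from \eqref{eq:H2}. For $1\le i\le m$, we write $Z_0^i\bar\sigma=-Z_0^{i-1}(t\bar f)$ and use \eqref{eq:f12}.

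\smallskip
\emph{Step 3: the force.} By \eqref{eq:cV}, the components of $F$ are
\[
F_i=R(\omega c\,\p_i\eta)+\dv(\omega V\p_i\eta-u\,\p_i\psi).
\]
After integrating by parts and using \eqref{eq:B}, the second integral in \eqref{eq:Wid} is bounded by $C\eps\Theta$ times
\[
\nn{\ell^{-1}d\,|R(c\nabla\eta)|^\tau_m}+\nn{\ell^{-1}|V\otimes\nabla\eta|^\tau_m}+\nn{\ell^{-1}|\nabla\psi\otimes\nabla\psi|^\tau_m}.
\]
Each function $H$ among $c$, $Rc$, $\nabla\eta$, $R\nabla\eta$ and $V/d$ satisfies $|H|\lesssim\eps\delta/d$. It also satisfies $\nn{|H|^\tau_m}\lesssim\eps\Theta$, by \eqref{eq:A} and \eqref{eq:tansig}. Since $\delta\le\ell$ and $|\nabla\psi|\lesssim\eps\ell$, Lemma~\ref{lem:prod} bounds the three norms by $C\eps^2\Theta$.
\end{proof}

\subsection{Improvement of the pointwise bounds}

\begin{lemma}\label{lem:point}
The bounds \eqref{eq:H2} hold with $\eps'$ in place of $\eps$.
\end{lemma}

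\begin{proof}
This is known on $(0,T_0]$, since $K_0\eps_0\le\lambda\eps$. Fix $T\in[T_0,T_1]$ and work on $I=(T/2,T]$, where $\ell^2\simeq t^{-1}\simeq T^{-1}$. A bound on $|G|_n$ by a radial function passes to $\bar G$ and $G'$. Such a bound also passes from $RG$ to $G'$, because $G'(r,\theta)=\frac1{2\pi}\int_0^{2\pi}s\,RG(r,\theta+s)\ud s$.

\smallskip
\emph{Step 1: bounds with a small loss.} Let $|\alpha|\le m$. By Lemmas~\ref{lem:Y} and~\ref{lem:W}, in quadratic mean over $I$,
\[
\|Z^\alpha\sigma\|_{H^2}\le\eps'\ell^{-1/2},\qquad\|Z^\alpha\psi\|_{H^3}\le\eps'\ell^{1/2},\qquad\nn{|\nabla^2\psi|_m^\tau}_{L^2(D)}\le\eps'\ell^{3/2}.
\]
The trace of $Z^\alpha\nabla\sigma$ is $O(\eps_0)$, since it is that of $Z^\alpha\nabla\sbl$. If $\alpha$ is not tangential, the trace of $Z^\alpha\nabla^2\psi$ vanishes by \eqref{eq:nontan}. If $\alpha$ is tangential, its quadratic mean on $I\times\p D$ is at most $\eps'\ell$, by the trace inequality
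\begin{equation}\label{eq:trace}
\|G\|^2_{L^2(\p D)}\lesssim\|G\|_{L^2(D)}\|G\|_{H^1(D)}.
\end{equation}
We apply \eqref{eq:annulus}, and then the embedding $H^2\subset L^\infty$ on each rescaled box $I\times\mathcal A_k$ of Appendix~\ref{app:calc}. This gives
\begin{equation}\label{eq:crude}
|\nabla\sigma|_{m-2}\le\eps'(1+\zeta)^{1/2},\quad|\nabla^2\psi|_{m-2}\le\eps'\ell(1+\zeta)^{1/2},\quad|\nabla^3\psi|_{m-2}\le\eps'\zeta^{-1/2}.
\end{equation}
Integrating from the wall and using $d\simeq\delta(1+\zeta)$, we find
\[
\frac{|\sigma|_{600}}{\delta}+\frac{|\psi|_{600}}{\ell\delta d}+\frac{|\psi'|_{600}}{\ell\delta^2}\le\eps'(1+\zeta)^{5/2}.
\]
On each rescaled box, $\|G\|_{C^{30}}\lesssim\|G\|_{L^\infty}^{19/20}\|G\|_{C^{600}}^{1/20}$. With \eqref{eq:H2}, this yields
\begin{equation}\label{eq:lossy}
\frac{|\sigma|_{30}}{\delta}+\frac{|\psi|_{30}}{\ell\delta d}+\frac{|\psi'|_{30}}{\ell\delta^2}\le\eps'(1+\zeta)^{1/8}.
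\end{equation}
This proves the lemma where $\zeta\lesssim1$. It remains to remove the loss in the region $\zeta\ge1$, where $\delta=\ell$.

\smallskip
\emph{Step 2: the fluctuation $\sigma'$.} Removing the angular mean in \eqref{eq:sys} gives
\[
MR\sigma=\dv G,\qquad G=\nabla\Delta\psi'-t^{-1}\nabla Z_0\psi'+F',
\]
where $F'$ is $F$ with the means of its polar components removed. We claim that $|G|_{27}\le\eps'\kappa$. For $\zeta\le1$, the first term is bounded by \eqref{eq:crude}, and the other two are at most $\eps'$ by \eqref{eq:bracket} and \eqref{eq:lossy}. For $\zeta\ge1$, \eqref{eq:bracket} and \eqref{eq:lossy} give
\[
|G|_{27}\le\eps'\bigl(\zeta^{-3+\frac18}+\ell^4+\zeta^{-2+\frac14}+\ell^4\zeta^{\frac14}\bigr),
\]
and the claim follows from $\ell\le1/\zeta$. Lemma~\ref{lem:ell}, applied to each $Z_0^iR\sigma$, now yields
\begin{equation}\label{eq:sigprime}
|\sigma'|_{24}\le\eps'\ell,\qquad|\nabla\sigma'|_{24}\le\eps'(\kappa+\ell d^{-1/2}).
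\end{equation}

\smallskip
\emph{Step 3: the mean $\bar\sigma$.} Here we use the choice of $\varphi_\infty$. The functions $\varphi(t)$ and $\varphi_\infty$ are equimeasurable, so $\int_D\Gamma(\varphi_\infty+\eta)=\int_D\Gamma(\varphi_\infty)$ for every continuous $\Gamma$ on their common range.

Fix $t\in I$ and an annulus $\mathcal A_k$ with $s:=2^{-k}\gtrsim\ell$. Let $\vartheta(d)$ be a smooth cutoff equal to $1$ on $\mathcal A_k$, supported in $\{s/4\le d\le2s\}$, with derivative $O(1/s)$. Choose $\Gamma$ whose derivative at $\varphi_\infty(x)$ is $\vartheta^2\bar\eta(t,x)$. As a function of $d$, $\varphi_\infty$ has derivative $-\omega/2$. So \eqref{eq:H2} and \eqref{eq:radial} show that the second derivative of $\Gamma$ is $O(\eps\ell/s)$. Since $|\varphi_\infty|\simeq d$ and $|\eta|\lesssim\eps d$, this second derivative vanishes between $\varphi_\infty(x)$ and $\varphi(t,x)$ unless $d(x)\simeq s$. Taylor's formula therefore gives
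\[
\int_D\vartheta^2\bar\eta^2=\int_D\vartheta^2\bar\eta\,\eta\lesssim\frac{\eps\ell}{s}\int_{\{d\simeq s\}}\eta^2\lesssim\eps^3\ell^3 .
\]
Thus $\bar\sigma$ has norm $O(\eps^{3/2}\ell\zeta^{-1/2})$ in $L^2$ of the rescaled box. By \eqref{eq:lossy}, its $H^{30}$ norm there is at most $\eps'\ell\zeta^{1/8}$. Its $H^{15}$ norm is then at most $\eps'\ell$. Together with \eqref{eq:lossy} and \eqref{eq:sigprime}, this proves
\begin{equation}\label{eq:sigsharp}
|\sigma|_{13}\le\eps'\delta .
\end{equation}

\smallskip
\emph{Step 4: the mean flow.} Recall that $\nabla\bar\psi=ax$. The angular mean of the vorticity equation, integrated once, is
\[
r\p_ta-r^{-2}\p_r(r^3\p_ra)=\overline{F^r}=-r^{-2}\p_r\Lambda,\qquad
\Lambda:=\overline{(R\eta)(x\cdot\nabla\eta')}-\overline{(R\psi)(x\cdot\nabla\psi')}.
\]
Multiplying by $r^2$ and integrating from the origin, we get
\[
\nabla a=x\Bigl(r^{-4}\Lambda+\int_0^1s^3\p_ta(sx)\ud s\Bigr).
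\]
In particular the smooth radial function $\Lambda$ is $O(r^4)$. By \eqref{eq:radial}, the division by $r^4$ costs four derivatives near the origin. From \eqref{eq:lossy} and \eqref{eq:sigprime},
\[
|\Lambda|_{23}\le\eps'\ell(\kappa+\ell d^{-1/2}),\qquad|\p_ta|_{19}\lesssim\ell^2|a|_{20}\le\eps'\ell^{4-\frac18}.
\]
The last bound passes to the integral in $s$, because $d(x)\le d(sx)$. Hence $|\nabla a|_{19}\le\eps'\ell(\kappa+\ell d^{-1/2})$. All the functions $Z^\alpha a$ and $Z^\alpha\bar\psi$ vanish on $\p D$. Two integrations from the wall give
\begin{equation}\label{eq:mean}
|a|_{19}\le\eps'\ell^2,\qquad|\bar\psi|_{19}\le\eps'\ell^2d .
\end{equation}

\smallskip
\emph{Step 5: the fluctuation $\psi'$.} By \eqref{eq:sys} and \eqref{eq:fsplit},
\[
R\psi=t^{-1}Z_0\sigma+aR\sigma-V\cdot\nabla\psi'-cR\psi' .
\]
Let $\zeta\ge1$. By \eqref{eq:sigsharp} and \eqref{eq:mean}, the first two terms are at most $\eps'\ell^3$ in $|\cdot|_5$. By \eqref{eq:lossy}, the last two are at most $\eps'\ell^3\zeta^{-3/4}$. So $|\psi'|_5\le\eps'\ell^3$, and then $|\psi|_5\le\eps'\ell^2d$ by \eqref{eq:mean}.
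\end{proof}

\paragraph{Conclusion.}
Choose $T_0$ large, then $K$ large, then $\eps_*$ small, so that $\eps'\le\eps/4$ in Lemmas~\ref{lem:Y}, \ref{lem:W} and~\ref{lem:point}. For a regular solution, the least constant for which \eqref{eq:H1}--\eqref{eq:H2} hold is a continuous function of $T_1\in[T_0,T^*)$. It is smaller than $\eps$ at $T_0$, and it is at most $\eps/2$ whenever it is at most $\eps$. Hence the bounds hold for all $T_1<T^*$.

If $T^*$ were finite, then \eqref{eq:H1}, together with \eqref{eq:stokes}, \eqref{eq:commuted} and \eqref{eq:Ff}, would bound $Z^\alpha\sigma$ and $Z^\alpha\psi$ in $L^\infty(0,T^*;H^2)$ for $|\alpha|\le m$. This contradicts Proposition~\ref{prop:local}. Proposition~\ref{prop:boot} and Theorem~\ref{thm:relax} are proved.\qed

\section{Formation of the current sheet: proof of Theorem \ref{thm:sheet}}

We bound the current from above by following trajectories. The limit and the lower bounds then come from the frozen trace.

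\paragraph{Upper bound.}
Taking the Laplacian of the transport equation for $\varphi$ gives
\[
(\p_t+u\cdot\nabla)(j-j_\infty)=-\{\Delta\psi,\varphi\}-2\sum_{i=1,2}\{\p_i\psi,\p_i\varphi\}-u\cdot\nabla j_\infty .
\]
By \eqref{eq:H2}, $|\psi|_3\lesssim\eps_0\ell d^2$ and $|\varphi|_2\lesssim d$. So \eqref{eq:bracket} shows that the right-hand side is $O(\eps_0\ell)$. Integration along trajectories gives $|j-j_\infty|\lesssim\eps_0\ell^{-1}$. On the other hand, \eqref{eq:H2} gives directly $|j-j_\infty|=|\Delta\eta|\lesssim\eps_0\ell d^{-2}$. These two bounds prove \eqref{eq:current}, and hence
\begin{equation}\label{eq:upper}
\|\Delta\eta(t)\|_{L^q}\lesssim\eps_0\ell^{-1+1/q},\qquad1\le q\le\infty .
\end{equation}

\paragraph{The limiting measure.}
Differentiate the identity $|\{\varphi_0<s\}|=|\{\varphi_\infty<s\}|$ from the left at $s=0$. By the coarea formula,
\[
\int_{\p D}\frac{\mathrm d\theta}{|B_0|}=\frac{2\pi}{\omega|_{\p D}} .
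\]
Since $\p_r\varphi_0=|B_0|$ on $\p D$, \eqref{eq:frozen} shows that $\p_r\eta(t)=\mu$ on $\p D$ for all $t$. For $g\in C^1(\overline D)$, we therefore have
\[
\int_Dg\,(j-j_\infty)=\int_{\p D}g\mu-\int_D\nabla g\cdot\nabla\eta .
\]
The last integral tends to zero by Theorem~\ref{thm:relax}. The $L^1$ bound in \eqref{eq:upper} extends the convergence to all continuous $g$, which proves \eqref{eq:sheet}.

\paragraph{Lower bounds.}
Assume that $\mu\not\equiv0$. By \eqref{eq:trace} and elliptic regularity,
\[
\|\mu\|_{L^2(\p D)}^2\lesssim\|\nabla\eta\|_{L^2}\|\Delta\eta\|_{L^2}.
\]
We know that $\|\nabla\eta\|_{L^2}\lesssim\eps_0\ell^{1/2}$ and $\|\Delta\eta\|_{L^2}\lesssim\eps_0\ell^{-1/2}$. The upper bound on each factor gives the matching lower bound on the other. This proves \eqref{eq:sharp} for $B$, and for $j$ with $q=2$. For $q>2$, interpolate $L^2$ between $L^1$ and $L^q$. For $q<2$, interpolate it between $L^q$ and $L^\infty$. In both cases \eqref{eq:upper} gives $\|\Delta\eta\|_{L^q}\gtrsim\ell^{-1+1/q}$, with a constant depending on the data.\qed

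\appendix

\section{Conormal calculus in the disc}\label{app:calc}

\paragraph{Commutators.}
Each $Z_ld$ is a smooth multiple of $d$. Each $[Z_{l_1},Z_{l_2}]$ is a smooth combination of $Z_1,Z_2$, and each $[Z_l,\p_i]$ is a smooth vector field. Thus $Z^\alpha\nabla^k-\nabla^kZ^\alpha$ is a smooth combination of operators $\nabla^iZ^\beta$ with $1\le i\le k$ and $|\beta|<|\alpha|$. Likewise, $d^k\nabla^k$ is a smooth combination of words of length at most $k$ in $Z_1,Z_2$, and conversely.

\paragraph{Boxes.}
Let $\mathcal A_k=\{2^{-k-1}<d\le2^{-k}\}$ for $k\ge0$; the set $\mathcal A_0$ is a disc. A \emph{box} is a set $(s/2,s]\times\mathcal A_k$. We rescale it by using the variables $(t/s,2^kd,\theta)$ if $k\ge1$, and $(t/s,x)$ if $k=0$. It then becomes one of two fixed Lipschitz domains. On these domains, the coordinate vector fields and $Z_0,\dots,Z_3$ are combinations of each other, with coefficients that are smooth uniformly in $k$ and $s$. A \emph{weight} is a positive function which varies by at most a fixed factor on each box. Products of powers of $d$, $\ell$ and $\delta$ are weights.

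\paragraph{Elementary inequalities.}
If $q>0$ is radial and nondecreasing in $r$, then
\begin{equation}\label{eq:hardy}
\|qd^{-1}G\|_{L^2(D)}\lesssim\|q\nabla G\|_{L^2(D)},\qquad G\in H^1_0(D).
\end{equation}
This follows from $r^{1/2}q|G|\le\int_r^1s^{1/2}q|\p_sG|\ud s$ and the one-dimensional Hardy inequality. It can be iterated, since $q/d$ is again nondecreasing. Radial integration, or the Poincar\'e inequality if $k=0$, gives
\begin{equation}\label{eq:annulus}
2^{k/2}\|G\|_{L^2(\mathcal A_k)}\lesssim\|G\|_{L^2(\p D)}+2^{-k/2}\|\nabla G\|_{L^2(D)}.
\end{equation}
The Sobolev embedding on each rescaled $\mathcal A_k$, followed by radial integration, gives
\begin{equation}\label{eq:embed}
\|d^{1/2}\nabla G\|_{L^\infty(D)}+\|G\|_{L^\infty(D)}\lesssim\sum_{|\alpha|\le2,\ \alpha\text{ spatial}}\|Z^\alpha G\|_{H^1(D)}.
\end{equation}

\begin{lemma}[Products]\label{lem:prod}
Let $q,q_1,q_2$ be weights and $0\le k\le n$. Assume that $|G|_{k,i}\le q_1$ and $|H|_{k,i}\le q_2$. If $|\beta|,|\gamma|\le n$ and $|\beta|+|\gamma|\le n+k$, then
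\[
\nn{q\,|Z^\beta G\,Z^\gamma H|_{0,i}}\lesssim\nn{qq_2|G|_{n,i}}+\nn{qq_1|H|_{n,i}}.
\]
The same holds at a fixed time for spatial words. It also holds with tangential words throughout, and then the weights may be multiplied by arbitrary positive functions of $r$.
\end{lemma}

\begin{proof}
For $k=i=0$, apply on each rescaled box the Gagliardo--Nirenberg--Moser inequality
\[
\|\p^\beta G\,\p^\gamma H\|_{L^2}\lesssim\|G\|_{L^\infty}\|H\|_{H^n}+\|H\|_{L^\infty}\|G\|_{H^n},\qquad|\beta|+|\gamma|\le n,
\]
and sum the squares over a partition of $(0,T]\times D$ into boxes. For tangential words, use the same inequality in $(t,\theta)$ at fixed $r$.

In general, distribute the derivatives $d\nabla$ by Leibniz' rule. The estimate is immediate if $|\beta|\le k$ or $|\gamma|\le k$. Otherwise, absorb $k$ letters and the derivatives $d\nabla$ into each factor, and apply the first case with $n-k$ in place of $n$.
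\end{proof}

\section{Well-posedness in conormal spaces}\label{app:wp}

A solution of \eqref{eq:sys} is \emph{regular} on $[0,T]$ if, for every word $\alpha$,
\[
Z^\alpha\psi\in L^\infty(0,T;H^3\cap H^2_0),\quad Z^\alpha\p_t\psi\in L^\infty(0,T;H^1_0),\quad Z^\alpha\sigma\in L^\infty(0,T;H^2\cap H^1_0).
\]
By \eqref{eq:embed}, $|\psi|_n=O(d^2)$ and $|\sigma|_n=O(d)$ for all $n$. So $u\cdot\nabla$ is a combination of the $Z_l$ whose coefficients have bounded conormal derivatives of all orders. This justifies the integrations by parts in Section~2. If $\alpha$ contains $Z_0$, then $Z^\alpha\psi$ and $Z^\alpha\sigma$ vanish at $t=0$.

\begin{proposition}\label{prop:local}
For smooth data satisfying the boundary conditions, there are $T^*\in(0,\infty]$ and a unique solution of \eqref{eq:sys} which is regular on $[0,T]$ for all $T<T^*$. If $T^*<\infty$, then $\|Z^\alpha\psi\|_{H^2}+\|Z^\alpha\sigma\|_{H^2}$ is unbounded on $(0,T^*)$ for some spatial word with $|\alpha|\le8$.

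Moreover, let $N$ be large in terms of $m$. For every $T_0$ there is $K_0$ such that, if $\eps_0$ is small enough, then $T^*>T_0$ and \eqref{eq:H1}--\eqref{eq:H2} hold on $[0,T_0]$ with $\eps=K_0\eps_0$.
\end{proposition}

\begin{proof}
\emph{Linear problems.} In \eqref{eq:stokes}, conormal regularity of $h$ and $\psi(0)$ passes to $\psi$. To see this, take difference quotients along the flow of $Z_l$, or along time dilations for $Z_0$, and argue by induction on the length of the word. These flows preserve the boundary conditions. At parameter $s$, they change each term of the equation by an operator of the same order with $O(s)$ coefficients.

For given $\psi$ with $d^{-2}|\psi|_n\in L^2_tL^\infty_x$ for all $n$ (spatial words), the equation for $\sigma$ is solved by characteristics. By \eqref{eq:bracket}, it preserves the bounds $|\sigma|_n=O(d)$, and gives $d^{-2}|\p_t\sigma|_n\in L^2_tL^\infty_x$. It therefore preserves conormal regularity in $H^2$.

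\smallskip
\emph{A priori estimates.} At a fixed time, and with spatial words of length at most $n$, let
\[
A_n=\sum_\alpha\|Z^\alpha\psi\|_{H^3},\qquad U_n=\sum_\alpha\|Z^\alpha\psi\|_{H^2},\qquad S_n=\sum_\alpha\|\Delta Z^\alpha\sigma\|_{L^2}.
\]
By \eqref{eq:embed}, $|\sigma|_6\lesssim S_8d$ and $|\psi|_6\lesssim\min(U_8d,A_8d^2)$. For $|\alpha|\le n$ and $n\ge8$, \eqref{eq:bracket}, \eqref{eq:hardy} and Lemma~\ref{lem:prod} give
\begin{gather*}
\|Z^\alpha f-u\cdot\nabla Z^\alpha\sigma\|_{H^2}+\|[\Delta,u\cdot\nabla]Z^\alpha\sigma\|_{L^2}\le C_n(S_8A_n+A_8S_n),\\
\|Z^\alpha F\|_{L^2}\le C_n(S_8S_n+U_8U_n).
\end{gather*}
With \eqref{eq:stokes} and induction on the length of the word, we deduce
\begin{equation}\label{eq:local}
\begin{gathered}
\frac{\mathrm d}{\mathrm dt}S_n\le C_n\bigl((1+S_8)A_n+A_8S_n\bigr),\\
U_n(t)^2+\int_0^tA_n^2\le C_nU_n(0)^2+C_n\int_0^t(1+S_8+U_8)^2(S_n+U_n)^2 .
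\end{gathered}
\end{equation}

\smallskip
\emph{Construction.} Iterate as follows. Given $\psi$, solve the transport equation for $\sigma$. Then solve the Stokes problem with right-hand side $h=\dv F-MR\sigma$ to obtain the next $\psi$. The estimates \eqref{eq:local} with $n=8$ bound the iterates on a time interval depending only on $S_8(0)+U_8(0)$. For $n>8$ they are linear in the quantities of order $n$, so these are bounded on the same interval.

Let $(\hat\psi,\hat\sigma)$ be a difference of two iterates. By \eqref{eq:bracket} and \eqref{eq:hardy}, $\|\{\hat\psi,\eta\}\|_{H^1}\lesssim S_8\|\hat\psi\|_{H^2}$. The corresponding difference of $h$ is bounded in $H^{-2}$ by $C(\|\hat\sigma\|_{H^1}+\|\hat\psi\|_{H^1})$. The basic energy estimates then give a contraction for small times, with $\hat\sigma\in L^\infty H^1$ and $\hat\psi\in L^\infty H^1\cap L^2H^2$. They also give uniqueness.

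This construction only requires $S_n(0)+U_n(0)<\infty$ for all $n$. It can therefore be restarted, which proves the continuation criterion. For small data, \eqref{eq:local} and Gronwall's lemma give $T^*>T_0$ and
\[
\sup_{t\le T_0}(S_n+U_n)+\|A_n\|_{L^2(0,T_0)}\le C(T_0)\eps_0
\]
up to any prescribed order $n$, provided $N$ is large in terms of $n$.

\smallskip
\emph{Regularity in time.} Fix $T<T^*$. Each statement below includes all spatial conormal derivatives. Assume that, for $i\le k$,
\[
Z_0^i\sigma,\ Z_0^i\psi\in L^\infty H^2,\qquad \p_tZ_0^i\psi\in L^2H^1 .
\]
This is known for $k=0$. By \eqref{eq:bracket} and \eqref{eq:hardy}, $Z_0^{k+1}\sigma=Z_0^k\bigl(t(R\psi-f)\bigr)\in L^\infty H^2$. Also $Z_0^{k+1}\psi\in L^2H^1_0$. Using \eqref{eq:bracket} again, we get $Z_0^{k+1}h\in L^2H^{-1}$, and the linear theory gives the assumption at order $k+1$.

Consequently $Z^\alpha h\in L^\infty H^{-1}$ for every $\alpha$. Apply the conormal version of \eqref{eq:stokes} to $\psi-\psi(0)$ on $(0,s)$. This gives
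\[
\|Z^\alpha\psi\|_{L^2(0,s;H^3)}+\|Z^\alpha\p_t\psi\|_{L^2(0,s;H^1)}=O(s^{1/2}).
\]
The Sobolev embedding in the variable $t/s\in(1/2,1]$ turns these into bounds that are uniform in time. Hence the solution is regular.

Each step of this argument uses a finite number of additional spatial derivatives, independent of $T$. So, if $N$ is large in terms of $m$, the norms that define regularity on $[0,T_0]$ are at most $C(T_0)\eps_0$ for $|\alpha|\le m$. On $[0,T_0]$ we have $\ell\simeq1$ and $\delta\simeq d$, with constants depending on $T_0$. By \eqref{eq:embed}, this gives \eqref{eq:H1}--\eqref{eq:H2}.
\end{proof}

\end{document}
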